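# Dimension, Entropy and Lyapunov Exponents per Unit Volume for Damped Hyperbolic and Parabolic Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider damped hyperbolic and parabolic systems on $\mathbb R^d$, and measures on their attractors which are invariant under translations of space and time. We prove that such a measure has a dimension per unit volume whenever its density of Lyapunov exponents has no atom at zero. Dimension, entropy and exponents per unit volume satisfy a formula of Ledrappier–Young type, although the spectrum may be continuous. The two tools are observation of the solution through Gaussian noise of time-dependent strength, and a trace bound for the linearized space-time operator.

## 1. Introduction

Collet and Eckmann [CE1, CE2, CE3] began the study of complexity per unit volume for dissipative equations in infinite domains. We continue it for the systems

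$$\eta^2\partial_t^2u+\partial_tu=\Delta u+F(u),\tag{1.1}$$

$$\partial_tu=A\Delta u+F(u),\tag{1.2}$$

where $x\in\mathbb R^d$, $u\in\mathbb R^N$ and $F$ is smooth. The number $\eta>0$ is arbitrary, $A+A^{\rm T}$ is positive definite, and $F$ need not be a gradient. The complex Ginzburg–Landau equation is of the form (1.2).

It is known that the attractors of such equations have a finite topological entropy per unit volume, and an $\varepsilon$-entropy per unit volume of order $\log(1/\varepsilon)$. See [CE1, CE2, CE3], the survey [Z], and [Ro] for invariant measures of a stochastic equation. The entropy can be positive [TZ]. These results give orders of magnitude. They do not say whether an $\varepsilon$-entropy, divided by $\log(1/\varepsilon)$, converges to a *dimension per unit volume*, nor which identity ties this dimension to the entropy and the Lyapunov exponents.

In finite dimension, the existence of the dimension of a measure without zero exponents is the Eckmann–Ruelle conjecture [ER]. It was proved by Barreira, Pesin and Schmeling [BPS], building on the formulas of Ledrappier and Young [LY]. Analogous relations per unit volume have long been used in physics [G, LPT]. However, those proofs, like the theory for compact attractors in Banach spaces [BY], use invariant manifolds associated with gaps between exponents. In infinite volume the exponents typically fill intervals, and these intervals often contain zero.

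We show that *the relations between dimension, entropy and exponents hold per unit volume, without any gap.* Let $\mu$ be a translation invariant measure on solutions. Let $h_\mu$ be its entropy per unit volume and time, $H_\varepsilon(\mu)$ its $\varepsilon$-entropy per unit volume, and $\nu$ its density of Lyapunov exponents. We construct a positive measure $\rho$, which distributes the entropy among the exponents, such that

$$\rho\big((0,\infty)\big)=\rho\big([-\infty,0)\big)=h_\mu,\qquad d\rho(\lambda)\le|\lambda|\,d\nu(\lambda).\tag{1.3}$$

For (1.1), $\nu$ is defined, and the inequality is asserted, only above the damping rate $-1/(2\eta^2)$ of the high frequencies. If $\nu(\{0\})=0$, then

$$\lim_{\varepsilon\to0}\frac{H_\varepsilon(\mu)}{\log(1/\varepsilon)}=\int\frac{d\rho(\lambda)}{|\lambda|}.\tag{1.4}$$

In general, the upper and lower limits exceed the integral by at most $\nu(\{0\})$. The precise statement is Theorem 8.3. The condition $\nu(\{0\})=0$ allows a continuous spectrum which crosses zero. Ruelle's inequality and the Kaplan–Yorke upper bound per unit volume are corollaries.

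The idea is to observe $u$ at time $t$ with precision $e^{-f(t)}$, and to study the information $I[f]$ obtained in this way. Heuristically, a bit with exponent $\lambda$ travels along a line of slope $-\lambda$ in the plane of $(t,f)$, and $I[f]$ counts the lines which meet the region $0\le s\le f(t)$. We make this precise for large concave polygons $f$. The main difficulty is to show that, when an edge of slope $-\lambda$ is moved, new information enters only near its foot and not at the many intermediate scales. This is done in Proposition 6.1.

Several ingredients are borrowed. The flux $j(\lambda)$ of Section 6 plays the role of the entropies along strong unstable foliations in [LY]. The density $\nu$ goes back to Ruelle [Ru], and a general ergodic theorem for cocycles of this kind is in [BHL]. The relation between information and estimation error is from [GSV, Za], and it was applied to dimensions in [WV]. Bounding small singular values by a determinant is in the spirit of [CS]. For two-dimensional subshifts, a formula relating dimension per site to entropy is in [ST].

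Sections 2–4 deal with the linearized equation. Section 5 introduces the observations and shows that the estimation error nearly solves that equation. Sections 6 and 7 compute the information of a polygon. In Section 8 we compare it with $H_\varepsilon(\mu)$ and $h_\mu$ and prove the theorem.

## 2. The linearized evolution

Throughout, $\mu$ is a probability measure on solutions of (1.1) or (1.2) defined on all of $\mathbb R^d\times\mathbb R$. We assume that $\mu$ is invariant under the translations of $\mathbb R^{d+1}$, and that for each multi-index $m$ there is a constant $C_m$ with

$$\sup_{x,t}|\partial^mu(x,t)|\le C_m\quad\text{almost surely.}\tag{2.1}$$

This is the usual situation on an attractor; see the remark after Theorem 2.6 in [CE3]. Ergodicity is not needed. We write $\mathbb E$ for expectations and $Q_L=[-L,L]^d$, with $L$ an integer.

Fix an even integer $k>d/2$, and let $\|z\|_n=\|(1-\Delta)^{n/2}z\|_{L^2}$. For (1.1) we set

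$$\mathcal D_u=\eta^2\partial_t^2+\partial_t-\Delta-F'(u),\qquad \lambda_*=-\frac1{2\eta^2},\qquad \mathbf z=(z,\dot z),$$

$$\|\mathbf z\|^2=\|z\|_{k+1}^2+\eta^2\|\dot z-\lambda_*z\|_k^2 .$$

For (1.2) we set $\mathcal D_u=\partial_t-A\Delta-F'(u)$, $\lambda_*=-\infty$, $\mathbf z=z$ and $\|\mathbf z\|=\|z\|_k$.

**Lemma 2.1.** *Let $\mathcal D_uz=r$. For every $\lambda>\lambda_*$,*

$$\partial_t\|\mathbf z\|^2\le2\lambda\|\mathbf z\|^2+C_\lambda\big(\|z\|_0^2+\|r\|_k^2\big).\tag{2.2}$$

*For (1.1) and $\lambda<\lambda_*$,*

$$\partial_t\|\mathbf z\|^2\ge2\lambda\|\mathbf z\|^2-C_\lambda\big(\|z\|_0^2+\|r\|_k^2\big).\tag{2.3}$$

**Proof.** For (1.1), put $p=\dot z-\lambda_*z$. Then

$$\dot z=\lambda_*z+p,\qquad \eta^2\dot p=\eta^2\lambda_*p+(\Delta-1)z+\big(F'(u)+1-\lambda_*/2\big)z+r .$$

The leading cross terms cancel, and

$$\big|\partial_t\|\mathbf z\|^2-2\lambda_*\|\mathbf z\|^2\big|\le C\|\mathbf z\|\big(\|z\|_k+\|r\|_k\big).$$

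For (1.2), one has $\partial_t\|z\|_k^2\le-c\|z\|_{k+1}^2+C\|z\|_k^2+\|r\|_k^2$. In both cases we conclude with $\|z\|_k\le\delta\|z\|_{k+1}+C_\delta\|z\|_0$. ∎

Let $U_t$ be the propagator of $\mathcal D_uz=0$ from time $0$ to time $t$. There is a $\lambda_0>0$ with $\|U_t\|\le e^{\lambda_0t}$ for $t\ge0$.

**Remark.** The difference $z$ of two solutions satisfies a linear equation of the same form, with smooth bounded coefficients. Since $k$ is even, $\|\mathbf z\|^2$ is the integral of a local density. If the two solutions are random and jointly stationary in $x$, we denote the expectation of this density by $\mathcal E(t)$. The same integrations by parts then give

$$\partial_t\mathcal E\le2\lambda\mathcal E+C_\lambda\mathbb E|z|^2\qquad(\lambda>\lambda_*).\tag{2.4}$$

We take $\lambda_0$ so large that $\mathcal E$ grows at most like $e^{2\lambda_0t}$. We require the same of the energy of $z$ with $k=0$ and weight $e^{-{\rm dist}(x,Q_L)}$.

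## 3. The density of Lyapunov exponents

We consider measurable, uniformly bounded families $X=X_u$ of operators between spaces $L^2(\mathbb R^d;\mathcal K)$, with $\mathcal K$ a Hilbert space. Sobolev spaces are put in this form by powers of $1-\Delta$. A family is *covariant* if translating $u$ by an element of $\mathbb Z^d$ conjugates $X_u$ by that translation. For covariant $M\ge0$, the trace per unit volume is

$$\tau(M)=\mathbb E\,{\rm Tr}\big(1_{[0,1]^d}\,M\,1_{[0,1]^d}\big).$$

This is a normal trace [LPV], so the usual rules for singular values apply [FK]. If $\varphi$ is continuous and nondecreasing with $\varphi(0)=0$, then $\tau\varphi(X^*X)=\tau\varphi(XX^*)$, and $\tau\varphi(M)$ increases with $M$. Since $k>d/2$, the map $E:\mathbf z\mapsto z\in L^2$ satisfies $\tau(E^*E)<\infty$.

When $\tau(M)<\infty$ we set

$$\ell(M)=\tfrac12\,\tau\log(1+M)\le\tfrac12\,\tau(M).$$

Along a differentiable family, $\ell(M)'=\frac12\tau\big((1+M)^{-1}M'\big)$. We will repeatedly use

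$$\ell(M+W^*BW)\le\ell(M)+\ell(CB)\quad\text{if } B\ge0,\ \ W^*W\le C(1+M).\tag{3.1}$$

To see this, let $V=W(1+M)^{-1/2}$. Replacing $B$ by $aB$ and differentiating in $a$ shows that $\ell(M+W^*BW)-\ell(M)=\ell(V^*BV)$. This equals $\ell(B^{1/2}VV^*B^{1/2})\le\ell(CB)$.

For $\lambda>\lambda_*$ define

$$\Lambda_T(\lambda)=\frac1T\,\tau\log^+\big(e^{-\lambda T}|U_T|\big)=\int(\sigma-\lambda)_+\,d\nu_T(\sigma).$$

Here $\nu_T$ is the distribution, per unit volume, of the finite-time exponents $T^{-1}\log|U_T|$. For a function $g$ on $[0,T]$ let

$$M_g=\int_0^Te^{2g(t)-2g(0)}\,U_t^*E^*EU_t\,dt .$$

By (2.2), $e^{-2\lambda T}U_T^*U_T\le1+C_\lambda M_g$ for $g(t)=-\lambda t$. Hence $\tau\big((e^{-2\lambda T}U_T^*U_T-1)_+\big)$ is finite, and so is $\Lambda_T(\lambda)$. For any function $g$ we write

$$g_R(t)=R\,g(t/R).$$

**Theorem 3.1.** *The limit $\Lambda=\lim_{T\to\infty}\Lambda_T$ exists on $(\lambda_*,\infty)$. Let $g$ be continuous and piecewise linear on $[0,a]$, with slopes $-\lambda_i$ on intervals of length $a_i$, where $\lambda_i>\lambda_*$. Let $\bar\lambda=\sum a_i\lambda_i/a$. Then*

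$$a\Lambda(\bar\lambda)\le\liminf_{R\to\infty}\frac{\ell(M_{g_R})}R\le\limsup_{R\to\infty}\frac{\ell(M_{g_R})}R\le\sum_ia_i\Lambda(\lambda_i).\tag{3.2}$$

**Proof.** Multiply (2.2), taken with $\lambda=\min\lambda_i$, by $e^{2g_R}$ and integrate. This gives $e^{-2\bar\lambda aR}U_{aR}^*U_{aR}\le C(1+M_{g_R})$, and therefore

$$\ell(M_{g_R})\ge aR\,\Lambda_{aR}(\bar\lambda+C/R).\tag{3.3}$$

For the upper bound, fix $S>0$ and a small $\delta>0$, and cut time into blocks of length $S$. Let $P_n$ be the propagator of the $n$-th block, multiplied by $e^{g_R((n+1)S)-g_R(nS)+\delta S}$. Put

$$B_n=(P_n^*P_n-1)_+,\qquad W_n=P_{n-1}\cdots P_0,\qquad M_n=\sum_{i<n}W_i^*B_iW_i .$$

By induction, $W_n^*W_n\le1+M_n$. Thus (3.1) gives $\ell(M_{n+1})\le\ell(M_n)+\ell(B_n)$. For a block inside the $i$-th interval, $\ell(B_n)=S\Lambda_S(\lambda_i-\delta)$ by invariance in time. The other blocks contribute a bounded amount.

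The part of $M_{g_R}$ coming from the $n$-th block has the form $e^{-2\delta nS}W_n^*B_n'W_n$, with $\tau(B_n')\le C_S$. By (3.1), adding all these parts to the last $M_n$ increases $\ell$ by a bounded amount. Hence

$$\limsup_{R\to\infty}R^{-1}\ell(M_{g_R})\le\sum_ia_i\Lambda_S(\lambda_i-\delta).\tag{3.4}$$

For linear $g$, (3.3) and (3.4) imply $\limsup_T\Lambda_T(\lambda')\le\liminf_S\Lambda_S(\lambda)$ whenever $\lambda<\lambda'$. The left side is a finite convex function of $\lambda'$, hence continuous. So $\Lambda$ exists, and (3.2) follows from (3.3) and (3.4). ∎

**Definition 3.2.** The *density of Lyapunov exponents* of $\mu$ is the measure $\nu=\Lambda''$ on $(\lambda_*,\infty)$.

Thus $\nu$ is the vague limit of $\nu_T$, it vanishes above $\lambda_0$, and $\Lambda(\lambda)=\int(\sigma-\lambda)_+d\nu(\sigma)<\infty$.

## 4. A space-time trace bound

We next show that there are few fields on a half-line of times which solve the linearized equation up to an exponentially small error. Fix $\lambda\ne\lambda_*$, two numbers $b,c>0$, and a sign $\pm$. Let

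$$\mathcal D^\lambda=e^{-\lambda t}\,\mathcal D_u\,e^{\lambda t},\qquad w(t)=b\,e^{-c(\pm t)_+}.$$

Let $\mathcal S$ be the closure of $\{(wy,\mathcal D^\lambda y):y\in C_c^\infty(\mathbb R^{d+1})\}$ in $L^2(\mathbb R^{d+1})\oplus L^2(\mathbb R;H^k)$. Let $G$ be the upper left block of the orthogonal projection onto $\mathcal S$. Then $G$ is covariant, $0\le G\le1$, and

$$\|(1-G)v\|\le\|r\|\qquad\text{for }(v,r)\in\mathcal S,\tag{4.1}$$

because $(1-G)v$ is the image of $r$ under the upper right block. For a bounded function $\phi(t)\geq0$ we write $\tau(\phi G)$ for $\tau(\phi^{1/2}G\phi^{1/2})$.

**Proposition 4.1.** *One has $\tau(1_{\pm t>0}\,G)<\infty$.*

**Proof.** Let $J=[-2n,2n]$. Define $K:L^2(J;H^k)\to L^2(\mathbb R^d\times J)$ by $Kr=y$, where $\mathcal D^\lambda y=r$. The Cauchy data vanish at the left end of $J$ if $\lambda>\lambda_*$, and at the right end if $\lambda<\lambda_*$.

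We claim that

$$\ell(b^2K^*K)\le Cn.\tag{4.2}$$

Take $\lambda>\lambda_*$; the other case follows by using (2.3) backward in time. Write $b^2K^*K$ as a sum over unit time intervals. The term for $[i,i+1]$ is $W_i^*B_iW_i$, where $W_ir$ consists of the Cauchy data of $y$ at time $i$ and of $r|_{[i,i+1]}$, and $\tau(B_i)\le C$. By (2.2), $W_i^*W_i\le C(1+M)$, where $M$ is the sum of the preceding terms. Now (3.1) gives (4.2).

Take the sign $+$, the other being symmetric. For $|s|\le n$ let $X_s=w(\cdot-s)K$. The projection onto $\{(X_sr,r)\}$ has upper left block $G_s=X_s(1+X_s^*X_s)^{-1}X_s^*$, and

$$\partial_s\ell(X_s^*X_s)=c\,\tau(1_{t>s}G_s).$$

Define $G^{(n)}$ like $G$, using only $y$ supported in $|t|<n$. Any $y$ supported in $|t-s|<n$ satisfies $y=K\mathcal D^\lambda y$. Therefore $G_s$ dominates the time translate of $G^{(n)}$, and invariance of $\mu$ gives $\tau(1_{t>s}G_s)\ge\tau(1_{t>0}G^{(n)})$.

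Integrating over $|s|\le n$, we find

$$2nc\,\tau(1_{t>0}G^{(n)})\le\ell(b^2K^*K)\le Cn .$$

Since $G^{(n)}$ increases to $G$ and $\tau$ is normal, the assertion follows. ∎

## 5. Noisy observations

A *profile* is a measurable function $f:\mathbb R\to[-\infty,\infty)$ which is locally bounded above. The corresponding observation is

$$Y(x,t)=e^{f(t)}u(x,t)+\xi(x,t),$$

where $\xi$ is a space-time white noise independent of $u$. Let

$$e_t[f]=\mathbb E\big|u(x,t)-\mathbb E(u(x,t)\mid Y)\big|^2 .$$

This is bounded and independent of $x$. It decreases when $f$ increases, since a weaker observation can be simulated from a stronger one. When $\int e^{2f}<\infty$, we define the information per unit volume by

$$I[f]=\lim_{L\to\infty}|Q_L|^{-1}\,I\big(u\,;\,Y|_{Q_L\times\mathbb R}\big),$$

where $I(\cdot\,;\cdot)$ is the mutual information.

We use the following identity [GSV, Za]. For a square integrable signal in Gaussian white noise, the derivative of the mutual information with respect to the signal-to-noise ratio is half the minimal mean square error. This remains true conditionally on other observations.

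We apply this in $Q_L$. At points far from the boundary, the error converges to $e_t[f]$ by the martingale theorem. Hence the limit $I[f]$ exists, and

$$0\le I[g]-I[f]\le\tfrac12\int\big(e^{2g}-e^{2f}\big)\,e_t[f]\,dt\qquad(f\le g).\tag{5.1}$$

Moreover, if $f_a$ is nondecreasing and Lipschitz in $a$,

$$I[f_{a_1}]-I[f_{a_0}]=\int_{a_0}^{a_1}\!da\int\partial_af_a(t)\,e^{2f_a(t)}\,e_t[f_a]\,dt.\tag{5.2}$$

**Lemma 5.1.** *Fix $\delta>0$, $p<\infty$ and a multi-index $m$. Assume $f\ge s$ on $[t-1,t+1]$. Then there is a function of the restriction of $Y$ to $(x,t)+[-1,1]^{d+1}$ which differs from $\partial^mu(x,t)$ by at most $Ce^{-(1-\delta)s}$ in $p$-th mean.*

**Proof.** We may assume $s>0$. Convolve $e^{-f}Y$ with $\partial^m$ of a smooth, compactly supported kernel of order $n$ at scale $\zeta=e^{-s/n}$. By (2.1), the bias is $O(\zeta^n)$. The noise is Gaussian, of size $O(e^{-s}\zeta^{-|m|-(d+1)/2})$. Take $n$ large. ∎

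The next lemma is the link with the linear theory.

**Lemma 5.2.** *Let $0<\beta<1$ and $\delta>0$. For each profile $f$ there are random fields $\bar u$ and $z$ such that $\bar u$ has law $\mu$, each derivative of $z$ is uniformly bounded, $\mathbb E|z(x,t)|^2=e_t[f]$, and:*

*i) For compactly supported $\varphi\in L^2$,*
$$\mathbb E\big(\langle\varphi,e^fz\rangle^2\mid\bar u\big)\le\|\varphi\|^2/(1-\beta).$$

*ii) If $f\ge s$ on $[t-1,t+1]$, then for every $m$,*
$$\mathbb E|\partial^mz(x,t)|^2\le Ce^{-2(1-\delta)s},\qquad\mathbb E|\partial_x^m\mathcal D_{\bar u}z(x,t)|^2\le Ce^{-3s}.$$

*The constants depend on $\beta,\delta,m$, but not on $f,x,t,s$.*

**Proof.** Observing $Y$ is equivalent to observing the pair

$$Y'=\beta^{1/2}e^fu+\xi',\qquad Y''=(1-\beta)^{1/2}e^fu+\xi'',$$

with independent noises. Draw $\bar u$ from the conditional law of $u$ given $Y'$, independently of everything else. Put $z=u-\mathbb E(u\mid Y',Y'')$. Adding $\bar u$ to the conditioning does not change this conditional expectation.

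Consequently, given $\bar u$, the mean square of $\langle\varphi,e^fz\rangle$ is at most the error of the estimator $(1-\beta)^{-1/2}\langle\varphi,Y''\rangle$. Since $\xi''$ is independent of $\bar u$, this proves i).

The first bound in ii) follows from Lemma 5.1. For the second, note that $(u,Y')$ and $(\bar u,Y')$ have the same law. By Lemma 5.1, all derivatives of $u-\bar u$ are therefore $O(e^{-3s/4})$ in fourth mean. Let

$$r=F(u)-F(\bar u)-F'(\bar u)(u-\bar u).$$

Its spatial derivatives are $O(e^{-3s/2})$ in mean square. The equation for $u$ reads $\mathcal D_{\bar u}u=F(\bar u)-F'(\bar u)\bar u+r$. Subtracting its conditional expectation gives $\mathcal D_{\bar u}z=r-\mathbb E(r\mid Y',Y'',\bar u)$, which proves ii). ∎

We will use this in the following form. Let $\chi_L(x)$ be a smooth cutoff with values in $[0,1]$, equal to 1 on $Q_L$, supported in $Q_{L+1}$, with derivatives bounded uniformly in $L$. Let $\psi(t)$ be square integrable with $0\le\psi\le e^f$, and put $z_L=\chi_L\psi z$.

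**Corollary 5.3.** *Let $G$ be covariant with $0\le G\le1$, and let $\phi(t)\ge0$ be bounded. Then*

$$\Big(\int\phi\,\psi^2e_t[f]\,dt\Big)^{1/2}\le\Big(\frac{\tau(\phi G)}{1-\beta}\Big)^{1/2}+\limsup_{L\to\infty}\Big(\frac{\|\phi\|_\infty}{|Q_L|}\,\mathbb E\|(1-G_{\bar u})z_L\|^2\Big)^{1/2}.\tag{5.3}$$

**Proof.** Write $z_L=Gz_L+(1-G)z_L$. By Lemma 5.2 i), the second moment operator of $z_L$ given $\bar u$ is at most $(1-\beta)^{-1}1_{Q_{L+1}}$. Thus

$$\mathbb E\|\phi^{1/2}Gz_L\|^2\le(1-\beta)^{-1}|Q_{L+1}|\,\tau(G\phi G).$$

Finally, $\tau(G\phi G)=\tau(\phi^{1/2}G^2\phi^{1/2})\le\tau(\phi G)$. ∎

In the applications, derivatives falling on $\chi_L$ contribute $O(L^{d-1})$ and disappear in the limit. We will not mention them again.

We also need a crude bound, analogous to the upper bounds on the $\varepsilon$-entropy in [CE1, CE3].

**Lemma 5.4.** *Let $0<\kappa<|\lambda_*|$. Let $f^T(t)=\kappa t$ for $t\le T$, and $f^T(t)=-\infty$ for $t>T$. Then $I[f^T]\le C(1+T)$ for $T\ge0$.*

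**Proof.** Let $u'$ be a copy of $u$, conditionally independent given the observation with profile $f^T$, and let $z=u-u'$. The quantity $\mathcal E^*=\sup_{t\le T}e^{2\kappa t}\mathcal E(t)$ is finite.

Mollify $z$ at a scale $\zeta\le1$, using only earlier times. Both $\nabla z$ and $\dot z$ are controlled by $\mathcal E$, and the mollifications of $u$ and $u'$ are both close to that of $e^{-\kappa t}Y$. Hence, for $t\le T$,

$$\mathbb E|z(x,t)|^2\le Ce^{-2\kappa t}\big(\zeta^2\mathcal E^*+\zeta^{-d-1}\big).$$

Integrate (2.4) from $-\infty$, with $\lambda_*<\lambda<-\kappa$. This gives $\mathcal E^*\le C\zeta^2\mathcal E^*+C\zeta^{-d-1}$. Taking $\zeta$ small, we get $\mathcal E^*\le C$, uniformly in $T$.

It follows that $e_t[f^T]\le Ce^{-2\kappa T}$ for $T\le t\le T+1$. By (5.1), $I[f^{T+1}]-I[f^T]\le C$. ∎

## 6. The flux of information

For $\lambda\ne0$ let $l_\lambda(t)=-\lambda t$, and define the *flux*

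$$j(\lambda)=|\lambda|\int_{\mathbb R}e^{-2\lambda t}\,e_t[l_\lambda]\,dt\ \in[0,\infty].\tag{6.1}$$

In view of (5.2), this is the rate at which information is gained when the infinite line $l_\lambda$ is translated in time.

One has $j(\lambda)=0$ for $\lambda>\lambda_0$. Indeed, by Lemma 5.1 two conditionally independent copies of $u$ satisfy $\mathcal E(t)\le Ce^{2\lambda_0(t-t')}e^{-2(1-\delta)\lambda|t'|}$ for $t'<\min(t,0)$, and we let $t'\to-\infty$.

The following proposition compares a long finite edge with the infinite line.

**Proposition 6.1.** *Let $\lambda>0$, and set*

$$j_T[f]=\lambda\int_{-T}^\infty e^{-2\lambda t}e_t[f]\,dt .$$

*i) If $f\le l_\lambda$, then $j_T[f]\ge j_T[l_\lambda]$, and $j_T[l_\lambda]$ increases to $j(\lambda)$ as $T\to\infty$.*

*ii) Fix $\delta>0$. Assume $f\ge l_\lambda$ on $[-T,\infty)$, and $f\ge(1+\delta)\lambda T$ on $[-T-2,-T+1]$. Then $j_T[f]\le j(\lambda)+o(1)$ as $T\to\infty$, uniformly in $f$.*

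*The same holds for $\lambda<0$, $\lambda\neq\lambda_*$, with all time intervals reflected and $|\lambda|$ in place of $\lambda$ in the prefactor and the height.*

**Proof.** Part i) is the monotonicity of $e_t$.

For ii), $e_t[f]$ is at most the error obtained by observing with profile $l_\lambda$ on $[-T,\infty)$ only. This error decreases to $e_t[l_\lambda]$ as $T\to\infty$. By dominated convergence, for each fixed $T_0$ the times $t\ge-T_0$ contribute at most $j(\lambda)+o(1)$. It remains to show that

$$\lim_{T_0\to\infty}\ \limsup_{T\to\infty}\ \sup_f\int_{-T}^{-T_0}e^{-2\lambda t}e_t[f]\,dt=0.\tag{6.2}$$

Choose $c>0$ with $2c<\lambda\min(1,\delta)$, and let $\lambda'=\lambda+c$. Let $G$ and $w$ be as in Section 4, with the exponent $\lambda'$, the sign $-$, and a large constant $b$. Take $z,\bar u$ from Lemma 5.2 with $\beta=\frac12$. Let $\chi(t)$ be a smooth step from 0 at $t=-T-1$ to 1 at $t=-T$, and put

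$$y=b^{-1}e^{-\lambda't}\chi\,\chi_L\,z .$$

This field decays exponentially as $t\to\infty$, so $(wy,\mathcal D^{\lambda'}y)\in\mathcal S$. We have $wy=\chi_L\psi z$, where $0\le\psi\le e^f$ for large $T$, and $\psi=e^{-\lambda t}$ on $[-T,0]$.

By Lemma 5.2 ii), applied with a sufficiently small loss in the exponent,

$$\limsup_{L\to\infty}\frac{\mathbb E\|\mathcal D^{\lambda'}y\|^2}{|Q_L|}\le\frac C{b^2}\Big(\int_0^\infty e^{-2\lambda't}dt+\int_{-T}^0e^{(2\lambda'-3\lambda)|t|}dt+e^{2\lambda'T-(2+\delta)\lambda T}\Big).$$

The last term comes from the step $\chi$, and it is there that we use the extra height of $f$ near $-T$. By the choice of $c$, the right side is at most $C/b^2$, uniformly in $T$ and $f$.

Now (4.1) and (5.3), with $\phi=1_{t<-T_0}$, give

$$\Big(\int_{-T}^{-T_0}e^{-2\lambda t}e_t[f]\,dt\Big)^{1/2}\le\big(2\,\tau(1_{t<-T_0}G)\big)^{1/2}+\frac Cb .$$

The operator $G$ does not depend on $T$ or $f$. By Proposition 4.1, the trace tends to 0 as $T_0\to\infty$. Letting then $b\to\infty$ proves (6.2).

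For $\lambda<0$, use the sign $+$ and $\lambda'=\lambda-c$, with $c$ chosen so that $\lambda'\ne\lambda_*$. ∎

## 7. Polygons

A *polygon* is a concave, piecewise linear function $f$ on $\mathbb R$ which tends to $-\infty$ at both ends. We require that it have finitely many vertices, all at positive height, and slopes $-\lambda$ with $\lambda\notin\{0,\lambda_*\}$.

Fix a sequence $R_n\to\infty$ and a free ultrafilter on it. Taking the limit along this ultrafilter, we define

$$\mathcal I_0[f]=\lim R_n^{-1}I[f_{R_n}],\qquad\mathcal I[f]=\lim_{\theta\downarrow0}\mathcal I_0[f+\theta].$$

On the set where it is positive, $f_R$ lies below a translate of a profile of Lemma 5.4. The remaining times contribute $O(1)$, by (5.1). Thus

$$0\le\mathcal I[f]\le C\big(\max f+|\{f>0\}|\big).\tag{7.1}$$

**Lemma 7.1.** *Let the polygons $f\le\tilde f$ agree for $t\le t_0$, with $s=f(t_0)>0$. Assume that for $t\ge t_0$ they are linear, with slopes $-\lambda'$ and $-\lambda$ respectively, where $0<\lambda<\lambda'$. Then*

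$$j(\lambda')\,s\Big(\frac1\lambda-\frac1{\lambda'}\Big)\le\mathcal I[\tilde f]-\mathcal I[f]\le j(\lambda)\,s\Big(\frac1\lambda-\frac1{\lambda'}\Big).\tag{7.2}$$

*The reflected statement holds for the leftmost edge.*

**Proof.** For the lower bound, use the family

$$f^a(t)=\min\big(\tilde f(t),\lambda'(a-t)\big),\qquad t_0+s/\lambda'\le a<t_0+s/\lambda .$$

It starts at $f$ and stays below $\tilde f$. Each $f^a$ lies below the moving line and coincides with it from a positive height downward. By (5.2), Proposition 6.1 i) and Fatou's lemma, $R^{-1}I[f^a_R]$ grows asymptotically at a rate at least $j(\lambda')$. Apply this to $f+\theta$ and $\tilde f+\theta$, and let $\theta\downarrow0$.

For the upper bound, fix a small $\theta>0$. Let $f^a=f+\theta$ for $t\le t_0$, and

$$f^a(t)=\max\big(f(t)+\theta,\ \lambda(a-t)\big)\qquad\text{for }t\ge t_0,$$

where $a$ runs from $a_0=t_0+(s+\theta)/\lambda'$ to $a_1=t_0+(s+\theta/2)/\lambda$. The profile $f^{a_0}$ differs from $f+\theta$ only where both are negative, and $f^{a_1}\ge\tilde f+\theta/2$.

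At $t_0$, the profile $f^a$ exceeds the moving line by at least $\theta/2$. Thus Proposition 6.1 ii) applies to a translate of $f^a_R$, with $T=R(a-t_0)$, uniformly in $a$. By (5.2),

$$\mathcal I_0[\tilde f+\theta/2]\le\mathcal I_0[f+\theta]+j(\lambda)(a_1-a_0).$$

Let $\theta\downarrow0$. ∎

By (7.1) and (7.2), $j$ is finite and is a nonincreasing function of $|\lambda|$ on each half-line, the point $\lambda_*$ being left out. Hence there is a positive measure $\rho$ on $[-\infty,0)\cup(0,\infty)$ such that, for almost every $\lambda$,

$$j(\lambda)=\rho\big((\lambda,\infty)\big)\quad(\lambda>0),\qquad j(\lambda)=\rho\big([-\infty,\lambda)\big)\quad(\lambda<0).$$

It vanishes above $\lambda_0$. Being defined by (6.1), it does not depend on the sequence or the ultrafilter. For $\lambda\neq0$, set

$$\Theta(\lambda)=\int_{\sigma\lambda>0}\Big(1-\frac\lambda\sigma\Big)_+d\rho(\sigma).$$

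Then $\Theta''=\rho/|\lambda|$ on each open half-line. For $\lambda>0$ one has $\Theta(\lambda)/\lambda=\int_\lambda^\infty j(\sigma)\sigma^{-2}d\sigma$, and similarly for $\lambda<0$.

**Proposition 7.2.** *There is a function $\Phi$ on $(0,\infty)$, with $\Phi(0+)=0$, such that for every polygon*

$$\mathcal I[f]=\Phi(\max f)+\int_{f>0}\Theta\big(-f'(t)\big)\,dt.\tag{7.3}$$

**Proof.** Apply (7.2) to a fine subdivision of $[\lambda,\lambda']$. Since $j$ is monotone, the Riemann sums converge, and

$$\mathcal I[\tilde f]-\mathcal I[f]=s\int_\lambda^{\lambda'}\frac{j(\sigma)}{\sigma^2}\,d\sigma=\frac s\lambda\,\Theta(\lambda)-\frac s{\lambda'}\,\Theta(\lambda').$$

So the difference between $\mathcal I[f]$ and the integral in (7.3) is unchanged when an outermost edge is rotated about its vertex.

Rotate the outermost edges until they align with their neighbors, and repeat. This reduces $f$ to a polygon with a single vertex, whose two slopes can then be changed at will. By invariance in time, the difference depends only on $\max f$. Finally, (7.1) gives $\Phi(0+)=0$. ∎

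We now bound the information contained in a corner by the number of exponents between its two slopes.

**Proposition 7.3.** *Let $\lambda_*<\lambda_1<\lambda_2$ and $\bar\lambda=(\lambda_1+\lambda_2)/2$, all three different from zero. There is a $c>0$, depending only on a bound for $|\lambda_i|$ and on $\lambda_0$, with the following property. Let the polygon $f^1$ have a vertex $(0,s)$ between edges of slopes $-\lambda_1$ and $-\lambda_2$, each of duration larger than $T$, where $T\le cs$. Let $f^0$ be obtained by replacing $f^1$ on $[-T,T]$ by its chord. Then*

$$0\le\mathcal I[f^1]-\mathcal I[f^0]\le T\big(\Lambda(\lambda_1)+\Lambda(\lambda_2)-2\Lambda(\bar\lambda)\big).\tag{7.4}$$

**Proof.** The left inequality is monotonicity. It suffices to prove the right one for $\mathcal I_0$, since it can then be applied to $f^i+\theta$.

Let $f^a=(1-a)f^0+af^1$. Choose a small $T_1>0$, so that the first edge covers $[-T-T_1,-T]$. Choose $\lambda_3>\lambda_*$ with $\lambda_1-1<\lambda_3<\lambda_1$. On $J=[-T-T_1,T]$, let $g^a$ be the continuous function equal to $f^a$ on $[-T,T]$ and of slope $-\lambda_3$ before $-T$. Then $g^a\le f^a$. At the left end $t_1$ of $J$, the inequality is strict and $g^a(t_1)$ is independent of $a$.

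Let $X_a$ map Cauchy data at time $Rt_1$ to the solution of $\mathcal D_uz=0$ on $RJ$, multiplied by $e^{g^a_R(t)-Rg^a(t_1)}$. Up to a time translation, $X_a^*X_a=M_{g^a_R}$. Put

$$G_a=X_a(1+X_a^*X_a)^{-1}X_a^*,\qquad\phi=f^1_R-f^0_R .$$

Then $\partial_a\ell(X_a^*X_a)=\tau(\phi G_a)$ and $\|(1-G_a)X_a\|\le1$.

Apply Lemma 5.2 to $f^a_R$, and take $\psi=e^{g^a_R}1_{RJ}$. Evaluating $X_a$ at $\bar u$, Duhamel's formula gives

$$z_L=X_a\big(e^{Rg^a(t_1)}\chi_L\mathbf z(Rt_1)\big)+z_L',$$

where $z_L'$ is the response to $\mathcal D_{\bar u}(\chi_Lz)$. We estimate both terms in mean square per unit volume.

- The argument of $X_a$ has size $O\big(e^{R(g^a(t_1)-(1-\delta)f^a(t_1))}\big)$. This is exponentially small in $R$ if $\delta$ is small.
- On $J$, both $f^a$ and $g^a$ lie within $CT$ of $s$. By Lemma 5.2 ii), $z_L'$ has size $O\big(R^2e^{R(s-\frac32s+CT)}\big)$. This is exponentially small if $c$ is small.

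Thus $(1-G_a)z_L$ is exponentially small, uniformly in $a$. Also $\|\phi\|_\infty=O(R)$, and $\psi=e^{f^a_R}$ on the support of $\phi$. Square (5.3) and insert it in (5.2). This gives

$$I[f^1_R]-I[f^0_R]\le\frac{1+\beta}{1-\beta}\Big(\ell(M_{g^1_R})-\ell(M_{g^0_R})\Big)+o(1).$$

We use the upper bound of (3.2) for $g^1$ and the lower bound for $g^0$. Letting $\beta\to0$, we see that $\mathcal I_0[f^1]-\mathcal I_0[f^0]$ is at most

$$T_1\Lambda(\lambda_3)+T\Lambda(\lambda_1)+T\Lambda(\lambda_2)-(2T+T_1)\,\Lambda\Big(\frac{2T\bar\lambda+T_1\lambda_3}{2T+T_1}\Big).$$

Let $T_1\to0$. ∎

## 8. The $\varepsilon$-entropy and the entropy

### 8.1. The $\varepsilon$-entropy of a measure

We use Kolmogorov's $\varepsilon$-entropy of a random field [K], also called its rate distortion function. Its relation to covering numbers per unit length is studied in [LT]. Let $\mathbf u$ be the state at time 0, that is, $(u,\partial_tu)$ for (1.1) and $u$ for (1.2). Set

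$$H_\varepsilon(\mu)=\lim_{L\to\infty}\frac1{|Q_L|}\inf\Big\{I\big(\mathbf u|_{Q_L};v\big)\ :\ \mathbb E\int_{Q_L}|\mathbf u-v|^2\le\varepsilon^2|Q_L|\Big\}.$$

The infimum is over random functions $v$ coupled to $\mathbf u$. The limit exists by subadditivity. We denote by $\underline{\dim}\,\mu$ and $\overline{\dim}\,\mu$ the lower and upper limits of $H_\varepsilon(\mu)/\log(1/\varepsilon)$ as $\varepsilon\to0$.

**Lemma 8.1.** *Let $\kappa>\lambda_0$, $\delta>0$ and $f(t)=1-\kappa|t|$. For large $R$,*

$$H_{\varepsilon_1}(\mu)\le I[f_R]\le H_{\varepsilon_2}(\mu)+C,\qquad\varepsilon_1=e^{-(1-\delta)R},\quad\varepsilon_2=e^{-(1+\delta)(1+\lambda_0/\kappa)R}.$$

**Proof.** Lemma 5.1 produces an admissible $v$ from $Y|_{Q_{L+1}\times\mathbb R}$. This gives the left inequality.

For the right one, let $v$ approximate the state at time $t_0=-R/\kappa$ with precision $\varepsilon_2$. We couple $v$ to $u$ through the restriction of this state to $Q_L$, independently of the noise. Let $u'$ be a conditionally independent copy of $u$ given $v$, and let $z=u-u'$.

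Interpolating on unit cubes with (2.1), we see that the mean energy of $z$ in $Q_L$ at time $t_0$ is at most $C|Q_L|e^{-2(1+\lambda_0/\kappa)R}$. The weighted energy estimate of Section 2 then gives, for $t\ge t_0$,

$$\mathbb E\int_{Q_L}|z(x,t)|^2dx\le Ce^{2\lambda_0(t-t_0)}\big(|Q_L|e^{-2(1+\lambda_0/\kappa)R}+L^{d-1}\big).$$

For $t<t_0$, $z$ is bounded and $f_R<0$. With $Y$ restricted to $Q_L\times\mathbb R$, we get

$$I(u;Y)\le I(u;v)+I(u;Y\mid v)\le I(u;v)+\tfrac12\int e^{2f_R}\,\mathbb E\int_{Q_L}|z|^2\,dx\,dt .$$

The last term is at most $C|Q_L|+C_RL^{d-1}$. Divide by $|Q_L|$ and let $L\to\infty$. ∎

### 8.2. The entropy per unit volume

Let $h_\mu$ be the Kolmogorov–Sinai entropy of $\mu$ under the translations by $\mathbb Z^{d+1}$. It is the counterpart, for a measure, of the topological entropy per unit volume of [CE2, CE3]. Let $I_{S,T}$ be the information of the profile equal to $S$ on $[0,T]$ and to $-\infty$ elsewhere. By subadditivity, $\iota(S)=\lim_{T\to\infty}I_{S,T}/T$ exists.

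**Lemma 8.2.** *One has $h_\mu=\sup_S\iota(S)$.*

**Proof.** For a finite partition $\alpha$ and a box $B\subset\mathbb Z^{d+1}$, let $\alpha^B$ be the join of the translates of $\alpha$ over $B$. Let $Y_B$ be the observation at level $S$ in the corresponding union of unit cubes.

By (2.1), there is a finite $\alpha$ whose atoms have diameter at most $\delta$ in $L^2([0,1]^{d+1})$. Then

$$I(u;Y_B)\le H(\alpha^B)+I(u;Y_B\mid\alpha^B)\le H(\alpha^B)+\tfrac12e^{2S}\delta^2|B| .$$

Hence $\iota(S)\le h_\mu$.

Conversely, let $\alpha$ be any finite partition. The observations in $[-n,n]^{d+1}$ at level $S$ determine $u$ in the limit $n,S\to\infty$. So the conditional entropy of $\alpha$ given these observations is less than $\delta$ for large $n$ and $S$. It follows that

$$H(\alpha^B)\le I(u;Y_B)+\delta|B|+o(|B|)$$

as all sides of $B$ tend to infinity. Thus $h_\mu\le\sup_S\iota(S)$. ∎

### 8.3. Existence of the dimension per unit volume

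**Theorem 8.3.** *Let $\mu$ be a measure on the solutions of (1.1) or (1.2), invariant under space-time translations and satisfying (2.1). Let $\nu$ be its density of Lyapunov exponents. There is a finite positive measure $\rho$ on $[-\infty,0)\cup(0,\lambda_0]$ with the following properties.*

*i) On $(\lambda_*,\infty)\setminus\{0\}$ one has $d\rho=|\lambda|\,\gamma(\lambda)\,d\nu$, with $0\le\gamma\le1$.*

*ii) $\rho\big((0,\infty)\big)=\rho\big([-\infty,0)\big)=h_\mu$.*

*iii) The number $D=\int d\rho(\lambda)/|\lambda|$ is finite, and*

$$D\le\underline{\dim}\,\mu\le\overline{\dim}\,\mu\le D+\nu(\{0\}).$$

*In particular, if $\nu(\{0\})=0$, the dimension per unit volume exists and equals $D$.*

**Proof.** We take the measure $\rho$ of Section 7.

*Proof of i).* Use Proposition 7.3 with $\lambda_1$ and $\lambda_2$ of the same sign. Then $f^0$ and $f^1$ have the same maximum, and (7.3) turns (7.4) into

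$$\Theta(\lambda_1)+\Theta(\lambda_2)-2\Theta(\bar\lambda)\le\Lambda(\lambda_1)+\Lambda(\lambda_2)-2\Lambda(\bar\lambda).$$

So $\Lambda-\Theta$ is convex on $(\lambda_*,0)$ and on $(0,\infty)$, which is i). Since $j$ is finite and $\nu$ is finite near 0, both $\rho$ and $D$ are finite.

*The function $\Phi$.* Write $h^+=\rho((0,\infty))$ and $h^-=\rho([-\infty,0))$, so that $\Theta(0\pm)=h^\pm$. Fix a small $\kappa>0$. Use Proposition 7.3 at the top of a polygon with a single vertex, with $\lambda_1=-\kappa$ and $\lambda_2$ slightly larger than $\kappa$. Now $\max f^1=s$ and $\max f^0=s-\kappa T$. Letting $\lambda_2\downarrow\kappa$, we obtain, for $T\le cs$,

$$0\le\Phi(s)-\Phi(s-\kappa T)-\kappa TD_\kappa\le T\big(\Lambda(\kappa)+\Lambda(-\kappa)-2\Lambda(0)\big)\le\kappa T\,\nu([-\kappa,\kappa]),$$

where

$$D_\kappa=\frac{2h^+-\Theta(\kappa)-\Theta(-\kappa)}\kappa=\frac{h^+-h^-}\kappa+\int\frac{d\rho(\sigma)}{\max(\kappa,|\sigma|)} .$$

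Sum over a geometric sequence of heights tending to 0. Since $\Phi(0+)=0$, we get

$$D_\kappa\le\Phi(s)/s\le D_\kappa+\nu([-\kappa,\kappa]).$$

The middle term is finite and independent of $\kappa$. Letting $\kappa\to0$ therefore gives

$$h^+=h^-,\qquad D\le\Phi(s)/s\le D+\nu(\{0\}).\tag{8.1}$$

*Proof of ii).* It remains to identify $h^+$ with $h_\mu$. For $f(t)=s-\kappa|t|$, with $-\kappa\ne\lambda_*$, formula (7.3) reads

$$\mathcal I[f]=\Phi(s)+\frac s\kappa\big(\Theta(\kappa)+\Theta(-\kappa)\big),\qquad0\le\Theta\le h^+ .\tag{8.2}$$

For fixed $S$, the profile $f_R$ exceeds $S$ during a time $2sR/\kappa-O(1)$. Hence $\mathcal I[f]\ge2s\,\iota(S)/\kappa$. Letting $\kappa\to0$ gives $\iota(S)\le h^+$. By Lemma 8.2, $h_\mu\le h^+$.

Conversely, let $\lambda,S>0$, and consider $f^a(t)=\min\big(S,\lambda t,\lambda(a-t)\big)$ for $a\ge2S/\lambda$. By (5.2) and Proposition 6.1 i), $I[f^a]$ grows with $a$ at a rate at least $j_{S/\lambda}[l_\lambda]$. On the other hand, $I[f^a]\le I_{S,a}+O(1)$. Thus $j_{S/\lambda}[l_\lambda]\le\iota(S)\le h_\mu$. Let $S\to\infty$ and then $\lambda\to0$, to find $h^+\le h_\mu$.

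*Proof of iii).* Let $f(t)=1-\kappa|t|$ with $\kappa$ large. By (8.1) and (8.2), for $0<\theta<1$,

$$(1-\theta)D\le\mathcal I[f-\theta]\le\mathcal I_0[f]\le\mathcal I[f]\le D+\nu(\{0\})+2h_\mu/\kappa .$$

The two outer terms do not depend on the sequence $R_n$ or on the ultrafilter. Therefore every limit point of $I[f_R]/R$ lies between $D$ and $D+\nu(\{0\})+2h_\mu/\kappa$. Apply Lemma 8.1, and let $\delta\to0$ and $\kappa\to\infty$. ∎

The function $\gamma$ is the analogue of the partial dimensions of [LY]. For (1.2), the theorem says that, if $\nu(\{0\})=0$,

$$h_\mu=\int_0^\infty\lambda\,\gamma(\lambda)\,d\nu(\lambda),\qquad\dim\mu=\int_{\mathbb R}\gamma(\lambda)\,d\nu(\lambda).$$

For (1.1), the dimension has the additional term $\int_{\lambda\le\lambda_*}d\rho/|\lambda|$, which is at most $2\eta^2h_\mu$.

**Corollary 8.4.** *Under the assumptions of Theorem 8.3,*

$$h_\mu\le\int_0^\infty\lambda\,d\nu(\lambda),\qquad\frac{h_\mu}{\lambda_0}\le\underline{\dim}\,\mu\le\overline{\dim}\,\mu\le\inf_{0<\kappa<|\lambda_*|}\frac{\Lambda(-\kappa)}\kappa .$$

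*If $\nu(\{0\})=0$, the dimension per unit volume is positive if and only if $h_\mu>0$.*

**Proof.** Only the last of the inequalities is not immediate from the theorem. By ii) and i),

$$\kappa D=\kappa D+h^+-h^-\le\int\frac{(\lambda+\kappa)_+}{|\lambda|}\,d\rho\le\Lambda(-\kappa)-\kappa\,\nu(\{0\}).$$

Combine this with iii). ∎

If $\int_{[-\kappa,\infty)}\lambda\,d\nu=0$, then $\Lambda(-\kappa)/\kappa=\nu([-\kappa,\infty))$. This is the Kaplan–Yorke dimension density used in [G, LPT].

### 8.4. Remaining questions

Theorem 8.3 concerns invariant measures, and it concerns averages: $H_\varepsilon(\mu)$ measures the error in mean square. It does not assert that the covering numbers of the whole attractor have a limiting dimension, because most points of an attractor need not be recurrent.

In finite dimension, the dimension of a measure can fail to exist in the presence of a zero exponent [LM]. Here only a positive *density* of exactly zero exponents could have this effect. We do not know whether that can occur for (1.1) or (1.2).

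Finally, equality in the Kaplan–Yorke bound would require $\gamma$ to be the indicator function of a half-line, apart from possible atoms of $\nu$. Whether this holds for physically relevant measures is not decided by our method.
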